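\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\T{{\mathbb T}}
\newcommand\A{{\mathcal A}}
\newcommand\B{{\mathcal B}}
\newcommand\CC{{\mathcal C}}
\newcommand\EE{{\mathcal E}}
\newcommand\FF{{\mathcal F}}
\newcommand\HH{{\mathcal H}}
\newcommand\II{{\mathcal I}}
\newcommand\KK{{\mathcal K}}
\newcommand\MM{{\mathcal M}}
\newcommand\NN{{\mathcal N}}
\newcommand\TT{{\mathcal T}}
\newcommand\XX{{\mathcal X}}
\newcommand\bT{{\mathbf T}}
\newcommand\bS{{\mathbf S}}
\newcommand\bP{{\mathbf P}}
\newcommand\sF{{\mathsf F}}
\newcommand\sD{{\mathsf D}}
\newcommand\sw{{\mathsf w}}
\newcommand\e{\varepsilon}
\newcommand\G{\Gamma}
\newcommand\Om{\Omega}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
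\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Large deviations of interface dynamics]{Large deviations of interface dynamics for Brownian particles at a fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider interacting Brownian particles with a Widom--Rowlinson interaction, at liquid--vapour coexistence, in a torus of side $L$ and dimension $d\ge3$. Temperature and interaction are fixed and time is speeded up by $L^3$. We prove large deviation bounds of order $L^{d-1}$ for the motion of the interface. The upper bound holds for all trajectories and the lower bound for all smooth ones. For smooth trajectories which are short, or close to a Mullins--Sekerka flow, the bounds agree and the rate is the Mullins--Sekerka action.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we estimate the probability that the interface of a conservative particle system follows a prescribed trajectory. The only large parameter is the size of the system. We first explain where the problem comes from.

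When the range of a Kac potential $J$ diverges, a lattice gas with exchange dynamics is described by the equation
\begin{equation}\label{GL}
\partial_tm=\nabla\cdot\big(\nabla m-\beta(1-m^2)J\star\nabla m\big),
\end{equation}
see \cite{LOP,GL1}. Giacomin and Lebowitz \cite{GL2} argued that an interface of size $L$ then moves, on times of order $L^3$, by the Mullins--Sekerka flow. For the Cahn--Hilliard equation this was proved in \cite{ABC,CCO}, using the spectral estimates of \cite{AF,Ch}. Orlandi \cite{Or} obtained the corresponding spectral estimate for \eqref{GL} in the plane.

This route from particles to interfaces passes through a mean field limit. The law of motion is expected to hold without it, with the true surface tension of the system, see Spohn \cite{Sp}. Deviations from the law should have a probability which is exponentially small in the area, with the quadratic action that goes back to Kawasaki and Ohta \cite{KO}.

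The published derivations of curvature driven motions known to us use a Kac limit \cite{DOPT}, fast stirring \cite{FMST}, zero temperature \cite{LST}, or an effective model in which the interface is a graph \cite{FS}. Interface actions have been studied by starting from a mesoscopic functional \cite{KORV,BBP}. For Brownian particles with a fixed interaction, the hydrodynamic limit of \cite{Va} concerns the scale $L^2$, on which curvature is invisible. At a fixed positive temperature, even a polynomial bound on the mixing time of the planar Ising model with plus boundary conditions is very recent \cite{GG}.

We work with the penetrable sphere fluid of Widom and Rowlinson \cite{WR}, with slightly rounded spheres. Its phase transition is known from \cite{Ru,CCK,GH}, and its mean field equation is a nonlocal conservation law of the same kind as \eqref{GL}. We take no mean field limit. There is therefore no front profile and no linearized operator, and the spectral estimate has to be replaced by something else.

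\subsection{Sketch of the proof}
A measure on trajectories with entropy of order $L^{d-1}$ has time averaged marginals with Dirichlet form of order $L^{d-4}$. The main point is to deduce the Gibbs--Thomson law from this bound. We do so by a balance of forces.

We displace only the particles within a logarithmic distance of the interface. The total force on them is negligible, and it is the sum of two terms. The first is the pressure of the two phases, which is needed with an error $o(1/L)$. This requires that droplets of size up to $\log L$ be in equilibrium, and we show that they can be erased over an almost vanishing barrier. The second term is the stress carried by the interface. We identify it with the thermodynamic surface tension, which is the formula of Kirkwood and Buff \cite{KB}, by deforming linearly a flat piece of interface. The stress outside the flat pieces is charged to the entropy. The outcome is a weak form of the Gibbs--Thomson law whose error is \emph{linear} in the excess free energy. This is what the stability argument needs.

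Several ideas are borrowed. The stress tensor is that of \cite{IK}. The covering by flat cylinders comes from the Wulff construction \cite{Bo,CP}, the exchange of two replicas from \cite{vdB}, canonical paths from \cite{JS}, and the general scheme for dynamical large deviations from \cite{KOV}. The relative energy of Section 7 is of the type used in \cite{FHLS}. We follow Dong \cite{Do}, who treats the Cahn--Hilliard equation, in closing the estimate with the $L^1$ distance and a backward harmonic test function.

\section{Notations and Results}
Throughout $d\ge3$. The constants $c,C$ do not depend on $L$, and $B_t(y)$ is the ball of radius $t$ around $y$.

\subsection{The particle system}
Let $J$ be a smooth radial function with $1_{\{|x|\le1-\delta_0\}}\le J\le1_{\{|x|\le1\}}$. For a finite configuration $\omega=\{x_i\}$ in the torus of integer side $L$ we set
$$
\Pi_\omega(u)=\prod_i(1-J(u-x_i)),\qquad H(\omega)=z\int(1-\Pi_\omega(u))\,du .
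$$
Let $\pi$ be the probability with density proportional to $e^{-H}$ with respect to the Poisson process of intensity $z$. Thus $z$ is both the inverse temperature and the activity, which is the coexistence line of the model. The dynamics
$$
dx_i=-\nabla_iH\,dt+\sqrt2\,dB_i
$$
is reversible for $\pi$. We speed it up by $L^3$ and call $\bP^L$ its stationary law on $[0,T]$. The empirical density $\rho^L=L^{-d}\sum_i\delta_{x_i/L}$ is a measure on the unit torus $\T$. Let $\XX$ be the space of weakly continuous paths of measures, with a uniform metric. We write $\XX_\delta(\rho)$ for its balls.

In Section 3 we define the densities $\rho_-<\rho_+$ of vapour and liquid and the surface tension $\tau>0$. We put $\varrho=\rho_+-\rho_-$, and $\rho(\chi)=\rho_-+\varrho\chi$ for an indicator function $\chi$.

A sequence of initial laws $f_0\pi$ is \emph{well prepared} for a smooth set $\Om_0\subset\T$ if $\rho^L$ is within $o(1)$ of $\rho(1_{\Om_0})$ on their supports and
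$$
f_0\le\exp\{(\tau\Per(\Om_0)+o(1))L^{d-1}\}.
$$
By Lemma \ref{prep}, an example is $\pi$ conditioned on a slowly shrinking neighbourhood of this profile.

\subsection{Smooth paths and their action}
A \emph{smooth path} is a smooth family $\Om=(\Om_t)_{t\le T}$ of sets of constant volume, with nonempty smooth boundaries $\G_t$. We denote by $\bar n$ the outer normal, by $\kappa=\dv\bar n$ the curvature and by $V$ the normal velocity, and we set $\bar\rho_t=\rho(1_{\Om_t})$. For $g$ on $\G_t$, let $g^e$ be its harmonic extension to both sides. The Dirichlet to Neumann operator $\NN$ is defined by $\int_{\G_t}w\,\NN g=\int\bar\rho\,\nabla w\cdot\nabla g^e$. We set $\bar\mu=(\tau/\varrho)\kappa^e$, and define the force $\bar U=\bar U^e$ and the action by
\begin{equation}\label{action}
\NN\bar U=\varrho V+\NN\bar\mu,\qquad \A(\Om)=\frac14\int_0^T\!\!\int\bar\rho\,|\nabla\bar U|^2 .
\end{equation}
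Thus $\partial_t\bar\rho=\dv(\bar\rho\nabla(\bar\mu-\bar U))$. The action vanishes exactly on the \emph{Mullins--Sekerka flow} with conductivities $\rho_\pm$.

\subsection{Weak solutions}
Fix $a_0>0$ small enough for Proposition \ref{entropy}. A pair $(\xi,X)$ of smooth vector fields on $\T$ is \emph{admissible} if $|\nabla X|\le a_0$ and
$$
\xi\cdot n+\nabla X:(\Id-n\otimes n)\le1\qquad\hbox{for all unit vectors }n .
$$
For an indicator function $\chi$ and $\mu\in H^1(\T)$ let
\begin{equation}\label{FF}
\FF(\chi,\mu)=\sup\Big\{\tau\int\chi\dv\xi+\varrho\int\chi\dv(\mu X):\ (\xi,X)\hbox{ admissible}\Big\}.
\end{equation}
Taking $X=0$ gives $\FF\ge\tau\Per(\chi)$. Equality holds for a smooth interface on which the Gibbs--Thomson law $\varrho\mu=\tau\kappa$ is satisfied.

A path $\rho=\rho(\chi)\in\XX$ is a \emph{weak solution with force $U\in L^2_tH^1$ and initial energy $e$} if, for some $\mu\in L^2_tH^1$ and almost all $t$,
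\begin{equation}\label{weak}
\partial_t\rho=\dv(\rho\nabla(\mu-U)),\qquad
\FF(\chi_t,\mu_t)+\int_0^t\!\!\int\rho\,\nabla\mu\cdot\nabla(\mu-U)\le e .
\end{equation}
We define $\II(\rho)$ as the infimum of $e+\frac14\iint\rho|\nabla U|^2$ over such $(e,U)$, and as $+\infty$ if there are none.

\subsection{Main Results}
We assume that $\delta_0$ is small and $z$ is large, depending only on $d$. They are then fixed.

\begin{thm}\label{main}
Let $\Om$ be a smooth path. Let $P^L$ be the law of the process started from data well prepared for $\Om_0$.
\begin{enumerate}
\item For every $\delta>0$, \ $\liminf_LL^{1-d}\log P^L(\XX_\delta(\bar\rho))\ge-\A(\Om)$.
\item There is $c_*>0$ such that, if $\int_0^T\|\NN\bar U\|_{C^{3/2}(\G_t)}dt\le c_*$, then also
$$
\lim_{\delta\to0}\limsup_LL^{1-d}\log P^L(\XX_\delta(\bar\rho))=-\A(\Om).
$$
The constant $c_*$ depends only on upper bounds for $T$, for finitely many derivatives of the path, and for the inverse of its tubular radius.
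\item If $\A(\Om)=0$, then for each $\delta>0$ there is $c>0$ with $P^L(\XX_\delta(\bar\rho))\ge1-e^{-cL^{d-1}}$ for large $L$.
\end{enumerate}
\end{thm}

Part (2) applies to every smooth path on a short time interval. It also applies to all paths which are smoothly close to a Mullins--Sekerka flow, on any interval on which this flow is smooth. Two intermediate results lead to Theorem \ref{main}. The first has no restriction on time or regularity.

\begin{thm}\label{upper}
For every closed $F\subset\XX$, \ $\limsup_LL^{1-d}\log\bP^L(F)\le-\inf_F\II$.
\end{thm}

The second is static. For $\nu=f\pi$ let $\HH(\nu|\pi)$ be the relative entropy and $D(\nu)=E_\pi\sum_i|\nabla_i\sqrt f|^2$. We write $X^L=X(\cdot/L)$. The total force tested against $X$ is
$$
\KK(X)=L^{2-d}\sum_i\big[\dv X^L(x_i)-X^L(x_i)\cdot\nabla_iH\big].
$$
The local activity $z_x(\omega)=ze^{H(\omega)-H(\omega+x)}$ lies between two positive constants. We set $\Lambda=\sum_{x\in\omega}\delta_x/z_x(\omega-x)$. The chemical potential $\mu^L$ is the measure $L(E_\nu\Lambda-1)$, rescaled to $\T$.

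\begin{thm}\label{GT}
Let $\chi$ be a nonconstant indicator function and $K<\infty$. There are $\delta_1,C>0$, locally uniform in $\chi\in L^1$, with the following property. Let $\nu_L=f_L\pi$ satisfy
\begin{equation}\label{hyp}
f_L\le e^{KL^{d-1}},\qquad D(\nu_L)\le\sD^2L^{d-4},\qquad\sD\ge1 .
\end{equation}
Assume that every limit point of $\rho^L$ on the supports of the $\nu_L$ is of the form $\rho(\chi')$, with $\|\chi'-\chi\|_1\le\delta\le\delta_1$. Then $\mu^L$ is relatively compact in the sense of distributions. If $\mu^L\to\mu$, then $\|\mu\|_{H^1}\le C\sD$ and
\begin{gather}
\limsup_L\Big|E_{\nu_L}\KK(X)+\int\rho(\chi)X\cdot\nabla\mu\Big|\le C_X\sD\sqrt\delta,\label{darcy}\\
\liminf_LL^{1-d}\HH(\nu_L|\pi)\ge\tau\int\chi\dv\xi+\varrho\int\chi\dv(\mu X)-C_{\xi,X}\sD\sqrt\delta .\label{gt}
\end{gather}
Here $X$ is any smooth field in \eqref{darcy}, and $(\xi,X)$ is any admissible pair in \eqref{gt}.
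\end{thm}

\begin{rem}
We do not prove a full large deviation principle. The functional \eqref{FF} does not exclude several interfaces lying on top of each other. The smallness condition in part (2) of Theorem \ref{main} is used only to show that it does not pay to create them. The case $d=2$ and lattice models are not covered.
\end{rem}

Sections 3 and 4 concern equilibrium. Section 5 shows that \eqref{hyp} implies local equilibrium, and Theorem \ref{GT} is proved in Section 6. Section 7 is deterministic. Theorems \ref{upper} and \ref{main} are proved in Section 8. The Appendix contains the construction of the paths which erase droplets.

\section{Equilibrium estimates}

\subsection{Two species}
Given $\omega^+=\omega$, let $\omega^-$ be a Poisson process of intensity $z\Pi_\omega$. We extend every law of $\omega$ in this way. Under $\pi$ the pair has a density proportional to $\prod_{x\in\omega^+,u\in\omega^-}(1-J(x-u))$ with respect to two independent Poisson processes of intensity $z$. This is symmetric in the two species.

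The \emph{system} $(\alpha,\beta)$ is obtained by using the intensities $z\alpha$ and $z\beta$, where $0\le\alpha,\beta\le1$ have compact support. Its partition function is $Z(\alpha,\beta)$, with $Z(0,0)=1$. Conditional laws of $\pi$ are systems. Each species is dominated by a Poisson process of intensity $z$, and therefore
\begin{equation}\label{lip}
|\log Z(\alpha,\beta)-\log Z(\alpha',\beta')|\le z\|\alpha-\alpha'\|_1+z\|\beta-\beta'\|_1 .
\end{equation}

For disjoint sets $P,M$ in a region $O$, the free energy of an interface between them is
$$
\sF(P,M)=\log Z(1_O,1_{O\setminus(P\cup M)})-\log Z(1_{O\setminus M},1_{O\setminus P}).
$$
\emph{It is increasing in $P$ and in $M$.} Indeed, the conditional intensity of the marginal $\omega^-$ increases with $\omega^-$ and $\beta$, and decreases with $\alpha$. By the comparison theorem of \cite{GK}, $\omega^-$ is then stochastically larger in the second system than in the first. The event $\omega^-\cap P'=\emptyset$ is thus less likely in the second, which is the monotonicity in $P$. For $M$, exchange the species.

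We also use the random cluster representation \cite{CCK,GH}. Join two particles $x,x'$ of equal sign with probability $J(x-x')$, and forget the signs. The resulting \emph{graph} is the Poisson random connection graph, weighted by $\prod\alpha+\prod\beta$ for each component. Under $\pi$ this weight is $2$.

\subsection{Cells}
We divide space into cubic cells of side $a=1/(100d)$. Two cells are adjacent if they touch. An \emph{animal} is a connected set of cells, $|A|$ is the number of cells of $A$, and a \emph{cluster} is a connected component. To \emph{fill} a cluster is to add the bounded components of its complement. If $A$ is an animal, the cells adjacent to $A$ in a given component of its complement form an animal \cite{Ti}.

Particles in equal or adjacent cells have the same sign. A cell is \emph{rough} if it is within distance $10$ of a cell without particles. Otherwise it is \emph{quiet}, and the particles near it have a common sign.

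A second classification uses only $\omega^+$. A cell is \emph{dense} if all cells within distance $3$ contain a plus particle, \emph{void} if none does, and \emph{bad} otherwise. Bad cells are rough, and a dense cell is never adjacent to a void one. The \emph{weight} $\sw_y$ of a cell is one plus the number of particles within distance $10$ of it.

A system is \emph{pure plus} if $\alpha$ is the indicator of a union of cells, and $\beta$ vanishes outside this set and on its boundary cells. The outside cells then count as occupied by plus particles. \emph{Pure minus} systems are defined by symmetry.

\begin{lem}\label{peierls}
Under $\pi$ or a pure system, the probability that a cell is empty, given the graph outside it, lies between $\frac12e^{-za^d}$ and $Ce^{-za^d}$. Hence all cells of a given set $A$ are rough with probability at most $e^{-cz|A|}$. Here $c,C$ depend only on $d$.
\end{lem}
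\begin{proof}
The components have weights in $[1,2]$, and the particles of one cell belong to one component. So filling a cell merges at most $C(d)$ components and creates at most one. For the second claim, choose $c|A|$ cells of $A$ at mutual distances larger than $21$.
\end{proof}

\begin{lem}\label{mixing}
If two pure plus systems coincide in $B_t(y)$, their marginals in $B_{t/2}(y)$ differ by at most $Ce^{-ct}$ in variation. In a pure system, covariances of local functions which are bounded by powers of the weights decay exponentially.
\end{lem}
\begin{proof}
Take two independent samples and the union of their rough sets. By Lemma \ref{peierls}, with probability $1-Ce^{-ct}$ no cluster of this union with diameter $t/10$ or more meets or surrounds $B_t(y)$. A quiet minus cell is always surrounded by a rough cluster. So there is an outermost shell in $B_t(y)\setminus B_{t/2}(y)$ which is quiet and plus in both samples. Exchanging the samples inside it preserves the product measure. This proves the first claim. Applied to two samples of one system it proves the second.
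\end{proof}

The systems $(1,1_O)$ therefore converge, as $O\uparrow\R^d$, to a Euclidean invariant \emph{liquid phase}. The \emph{vapour phase} is its image under the exchange of species. We call $\rho_\pm$ the densities of $\omega^+$ in the two phases. By Lemma \ref{peierls}, $\rho_-<\rho_+$.

To \emph{explore} from a set of cells is to reveal $\omega^+$ on this set, on the bad clusters which touch it, and as far as is needed to classify the adjacent cells. Consider a remaining component whose boundary is dense. Its conditional law is pure plus, since $\Pi=0$ on a thick layer along the boundary. If the boundary is void the law is pure minus. Different components are independent. When we explore from the outside of a ball, each boundary is connected and so has a single type.

\subsection{The stress}
Let $\Pi^i$ be the product $\Pi_\omega$ without its $i$-th factor. Let $\delta_{[x,u]}$ be the uniform probability on the segment $[x,u]$. The stress is the matrix measure
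$$
\bT_0=(\omega+z\Pi_\omega\,du)\,\Id-z\sum_i\int\nabla J(u-x_i)\otimes(u-x_i)\,\Pi^i(u)\,\delta_{[x_i,u]}\,du .
$$
Since $\nabla_u\Pi_\omega=-\sum_i\nabla J(u-x_i)\Pi^i$, every vector field $\Xi$ satisfies
\begin{equation}\label{virial}
\sum_i\big[\dv\Xi(x_i)-\Xi(x_i)\cdot\nabla_iH\big]=\int\nabla\Xi:d\bT_0 .
\end{equation}
Let $\bT(x)$ be the convolution of $\bT_0$ with a fixed radial mollifier supported in $B_{1/2}$. On the cell $y$ we have $|\bT|\le C\sw_y$.

The stress is the conditional mean, given $\omega^+$, of a sum over particles and opposite pairs which is symmetric in the species. Its mean is therefore unchanged when the species are exchanged. In both phases it equals $p\,\Id$, with the same $p$.

Multiply \eqref{virial} by $\sum_i\psi(x_i)$ and integrate by parts in a pure phase. The result is $\rho_\pm\int\psi\dv\Xi$. Letting $\psi$ and $\Xi$ vary slowly and using Lemma \ref{mixing}, we find
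\begin{equation}\label{response}
\int\mathrm{Cov}_\pm(\bT(x),\omega(dx'))=\rho_\pm\,\Id .
\end{equation}

\subsection{The surface tension}
Let $\sF(Q,h)$ be the value of $\sF(P,M)$ when $O=Q\times[-h-2,h+2]$ and $P,M$ are the two layers $|x_d|>h$. By \eqref{lip}, $\sF(Q,h)$ is additive in $Q$, up to $Ch$ times the size of the cuts. Tiling a large cube by copies of a parallelepiped $Q$ we get a number $\tau_h$ with
\begin{equation}\label{tau}
|\sF(Q,h)-\tau_h\,\mathrm{area}(Q)|\le Ch\,\mathrm{area}(\partial Q).
\end{equation}
By monotonicity $\tau_h$ decreases in $h$, and we set $\tau=\lim_h\tau_h$. The quantity $e^{-\sF}$ is the probability, in the first of the two systems, that no component of the graph meets both layers. This event requires a rough animal of at least $c\,\mathrm{area}(Q)$ cells. Hence $\tau>0$.

\subsection{Three scales}
We use
$$
\ell=(\log L)^5,\qquad R\simeq(\log L)^{1/(2d)},\qquad k=R^{1/(10d)},
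$$
with $L/R$ an integer. Note that $e^{-ck}$ is smaller than any power of $1/\log L$.

A bad cluster and its cells are \emph{big} if its diameter is at least $k$, and \emph{small} otherwise. The \emph{local phase} $\sigma$ is $0$ on big cells. On a maximal filled small cluster it is $1$ or $0$ according as the outer boundary is dense or void. Elsewhere it is the indicator of the dense cells. It jumps only next to big cells. We define $\chi^L$ in the same way, with $\ell/10$ in place of $k$.

For $x$ in the cell $y$, let $\bS(x)$ be the conditional mean of $\bT(x)-p\,\Id$ under $\pi$, given the exploration from the outside of $B_{4k}(y)$. By Lemma \ref{mixing},
\begin{equation}\label{Sbound}
|\bS(x)|\le Ce^{-ck}+C\sum_{y'\ \mathrm{big},\ |y'-x|\le4k}\sw_{y'}\,e^{-c|x-y'|}.
\end{equation}

\section{Flat pieces of interface}
Fix a small $\e>0$. A \emph{cylinder} $\CC$ is a rotated and translated copy of $[-r,r]^{d-1}\times[-\e r,\e r]$, with $c_\e R\le r\le R$. Its axis $n$ points from the \emph{liquid face} to the \emph{vapour face}. We write $|\CC|=(2r)^{d-1}$, and $\CC^\circ$ for the points of $\CC$ at distance at least $5k$ from $\partial\CC$.

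The \emph{defect set} $\Delta$ consists of the cells within distance $20$ of $\partial\CC$ which are big, or within distance $40$ of the lateral boundary, or near a face but with the wrong value of $\sigma$. We fix a large $C_0(d)$ and call $\CC$ \emph{clean} if
\begin{enumerate}
\item[(a)] $|\Delta|\le C_0\e|\CC|$;
\item[(b)] the big cells within distance $10k$ of $\partial\CC$ have total weight at most $\e|\CC|$;
\item[(c)] the big cells in $\CC$ have total weight at most $\e^{-1/8}|\CC|$.
\end{enumerate}
The number of possible defect sets is at most $\exp(C\sqrt\e\,|\CC|)$.

We shall use the following \emph{confinement property}. A minus particle in a cell with $\sigma=1$ lies in a filled small cluster with dense boundary. A chain of minus particles with steps at most $3$ cannot leave this cluster. The same holds for plus particles in cells which have $\sigma=0$ and are not big.

\begin{lem}\label{cut}
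There is an event $\mathrm{Cut}(\CC)$, determined by the graph in $\CC$, which occurs whenever $\CC$ is clean. For large $L$ its probability under $\pi$, given the graph at distance more than $k$ from $\CC$, is at most $\exp\{-(\tau-C\sqrt\e)|\CC|\}$.
\end{lem}
\begin{proof}
Let $\mathrm{Cut}$ be the event that, after deleting the particles in one of the possible defect sets, no path in $\CC$ joins the two faces. Paths have a single sign, so this follows from cleanliness by confinement.

We compare the conditional graph with an independent graph of the pure system $(1,1_O)$, where $O$ is the box obtained by enlarging $\CC$ by $2k$ on every side. Consider paths of cells, each rough in one of the two graphs, which join the distances $30$ and $k-30$ from $\CC$. By Lemma \ref{peierls}, there are $j$ disjoint such paths with probability at most $e^{-kj}$. Take $j=\lceil2\tau|\CC|/k\rceil$.

If there are fewer, Menger's theorem gives $j$ cells which block all such paths. Choosing these cells, and filling the empty cells near them, costs a factor $e^{Cj\log r}=e^{o(|\CC|)}$ and does not affect $\mathrm{Cut}$. There is then a shell around $\CC$ which is quiet in both graphs. The particles of such a shell are all connected, so exchanging the graphs inside the outermost one preserves the product measure. It is therefore enough to bound the probability of $\mathrm{Cut}$ in the pure system.

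There we empty the defect set, and a layer along the lateral boundary of the prism in $O$ over the base of $\CC$. This costs $\exp(C\sqrt\e|\CC|)$ and disconnects the two ends of the prism. We conclude by \eqref{lip} and \eqref{tau}.
\end{proof}

\begin{lem}[Kirkwood--Buff formula]\label{KB}
Consider any system with $\alpha=\beta=1$ within distance $100dR$ of $\CC$. For large $L$, the probability that $\CC$ is clean and violates
\begin{equation}\label{kb}
\Big|\int_{\CC^\circ}\bS+\tau|\CC|(\Id-n\otimes n)\Big|\le C\e^{1/8}|\CC|
\end{equation}
is at most $e^{-ck}$.
\end{lem}
\begin{proof}
\emph{Step 1: two typical properties.} Explore from the distance $50dR$. The bad clusters which are not found lie in pure systems. So, with probability $1-e^{-ck}$, every big cluster which meets $\CC$ reaches that distance.

Let $F_y$ be the maximal filled small cluster containing $y$, or $\{y\}$ if there is none. By the same argument, the square of its weight has bounded conditional mean given the outside of $B_{4k}(y)$. It is at most $k^{2d+2}$, except with probability $e^{-ck}$. Split the cells near $\partial\CC$ into $Ck^d$ classes of well separated cells, and apply Hoeffding's inequality in each class. With probability $1-e^{-ck}$ we get
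\begin{equation}\label{sq}
\sum_{\mathrm{dist}(y,\partial\CC)\le40}\sw(F_y)^2\le C|\CC| .
\end{equation}

\emph{Step 2: walls.} Fix a possible defect set $\Delta$. Condition on all particles outside $\CC\setminus\Delta$. Condition also on the minus particles joined to the liquid face by a chain in $\CC\setminus\Delta$ with steps at most $3$. Let $P$ be the $3$-neighbourhood of these particles and of the face. It contains no further minus particle. Define $M$ in the same way, with plus particles and the vapour face. By confinement we may assume that $P$ and $M$ stay within distance $2k$ of their faces.

The unrevealed plus particles in cells farther than $3/2$ from the places allowed to minus particles form an independent Poisson process. The same is true with the species exchanged. Let $(\alpha,\beta)$ be the system formed by the other unrevealed particles. Away from $\Delta$ it is of pure plus form near $P$ and of pure minus form near $M$. Let $(\alpha^\circ,\beta^\circ)$ be the pure plus system obtained by exchanging $\alpha$ and $\beta$ near $M$ and forbidding minus particles within distance $5$ of $\Delta$.

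Fix a matrix $A$ with $|A|\le1$ and let $A_s=\Id+sA$. Keeping the profiles fixed, replace $J$ by $J(A_s\cdot)$ and $z$ by $z\det A_s$ in these two systems. This amounts to mapping the profiles by $A_s$, and Lemmas \ref{peierls} and \ref{mixing} still hold for small $s$. Put $\sF_s=\log Z_s(\alpha^\circ,\beta^\circ)-\log Z_s(\alpha,\beta)$. We restore the profiles near $\Delta$ by \eqref{lip}, and we flatten the walls by monotonicity. Then \eqref{tau} gives
\begin{equation}\label{Fs}
\sF_0\le(\tau+C\e)|\CC|,\qquad
\sF_s\ge\big(\tau+s\tau A:(\Id-n\otimes n)-Cs^2-C\e\big)|\CC| .
\end{equation}

\emph{Step 3: the skeleton.} Explore from the cells within distance $10$ of $\Delta$, and fill the small clusters which are found. Let $\Sigma$ be the explored set, together with its plus particles. Suppose that $\CC$ is clean with defect set $\Delta$, and that the properties of Step 1 hold. Then $\Sigma$ contains all big cells of $\CC$. Each remaining component has a boundary of a single type, which is the right one if the component touches a face. In $\CC$ the weight of $\Sigma$ is at most $C\e^{-1/8}|\CC|$. Within distance $10k$ of $\partial\CC$ it is at most $C\sqrt\e|\CC|$, by \eqref{sq} and the Schwarz inequality. We consider only skeletons which arise in this way.

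Write the law of $\Sigma$ in the deformed system as $e^{\Psi(s,\Sigma)+\sF_s}d\Sigma$, with $d\Sigma$ independent of $s$. The logarithmic derivative in $s$ of the weight of $\omega^+$ is the integral of a stress, equal to $A:\bT$ at $s=0$. Hence $\Psi'(s)=\int(t_s-t_s^\circ)\,dx$. Here $t_s(x)$ is the mean of that stress given $\Sigma$, and $t^\circ_s(x)$ is its mean in $(\alpha^\circ,\beta^\circ)$.

In a ball at distance $10$ from $\Sigma$, the conditional system coincides with $(\alpha^\circ,\beta^\circ)$ or with its image under the exchange of species. The $s$-derivative of $t_s(x)$ is a mean plus an integral of covariances. So Lemma \ref{mixing} and the symmetry of the mean stress give
$$
|t_s(x)-t^\circ_s(x)|+|\partial_st_s(x)-\partial_st^\circ_s(x)|\le C\sum_{y\in\Sigma}\sw_ye^{-c|x-y|}.
$$
This bound is linear in the weights also next to $\Sigma$. Indeed $|\nabla J|^2\le CJ$, so that $\sum_i|\nabla J(u-x_i)|\Pi^i\le C\sqrt{\sw}$, and the double sums in the second derivative are at most $C\sw$.

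For $x\in\CC^\circ$, the set $\Sigma$ and the exploration which defines $\bS(x)$ agree in $B_{2k}(x)$. Therefore
$$
\Big|\Psi'(0)-A:\!\int_{\CC^\circ}\!\bS\Big|\le C\sqrt\e|\CC|,\qquad|\Psi''|\le C\e^{-1/8}|\CC| .
$$
Take $s=\e^{1/4}$, and note that $\int e^{\Psi(s)}d\Sigma\le e^{-\sF_s}$. By Taylor's formula, the skeletons with $\Psi'(0)\ge q$ have probability at most
$$
\exp\{\sF_0-\sF_s-sq+C\e^{3/8}|\CC|\}.
$$
Choose $q=(-\tau A:(\Id-n\otimes n)+C'\e^{1/8})|\CC|$ with $C'$ large. By \eqref{Fs} the bound is then at most $\exp(-\e^{3/8}|\CC|)$. It remains to sum over $\Delta$ and over finitely many matrices $\pm A$.
\end{proof}

\section{Local equilibrium}
In Sections 5 and 6 the measure $\nu=f\pi$ satisfies \eqref{hyp}. An event is \emph{negligible} if its $\pi$-probability is at most $e^{-K'L^{d-1}}$, where $K'\gg K$. Such events contribute nothing to the expectations below, and we discard them.

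We set $\eta=1/(10d)$ and fix $\vartheta\ll\eta$, depending only on $d$. The sign $\lesssim$ denotes an inequality up to a factor $CL^{C(d)\vartheta}$.

\subsection{The cut off}
Let $n_L=K_0z^{-1}\log L$, and let $\e_0>0$ be small, depending on $d$. A set $S$ of cells is \emph{$j$-thin at $y$} if
$$
|A\cap S|\le j(\e_0|A|+n_L)\qquad\hbox{for all animals $A\ni y$ with }|A|\le\log^2L .
$$
If $j\e_0\le1/2$, clusters of a $j$-thin set have at most $2jn_L$ cells.

A cell is \emph{flagged} if the rough set is not $1$-thin at it, or if it contains more than $\frac12\log L$ particles. By Lemma \ref{peierls} we can choose $K_0=K_0(d)$ so that, for large $z$, any $j$ cells at mutual distances $\ell$ are all flagged with probability at most $L^{-100dj}$.

A cell is \emph{marked} if the bad set is not $3$-thin at it, or if it contains more than $\log L$ plus particles. The cut off $\theta(x;\omega)$ is a smooth function of the distance from $x$ to the marked cells. It equals $1$ up to distance $10\ell$ and $0$ from $11\ell$ on, and $|\nabla\theta|\le C/\ell$.

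A cell $y$ is \emph{tame} if the rough set is $j_0$-thin throughout $B_{9\ell}(y)$. An empty cell is bad or void, and given $\omega^+$ the void cells are empty independently with probability $e^{-za^d}$. Hence, for a suitable $j_0(d)$, the following holds. If the bad set is $4$-thin in $B_{9.5\ell}(y)$, then $y$ is tame with conditional probability $1-L^{-50d}$. This covers all cells where $\theta<1$. A cell is \emph{critical} if it is tame and within distance $3\ell$ of a flagged cell.

We divide the torus into blocks of side about $\ell$. A block is \emph{heavy} if it contains at least $\log^2L$ big cells. For a set $\B$ of blocks, consider the cells within distance $50\ell$ of $\B$ or of a flagged cell. Let $W(\B)$ be the weight of those which lie in rough clusters of diameter at least $k$. We write $W$ when $\B$ is the set of heavy blocks. Finally, let $\bar\lambda=L^{-d}\int d\Lambda$ and $\mu_0=L(\bar\lambda-1)$.

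\begin{lem}\label{apriori}
There is $c_1>0$ such that $E_\pi e^{c_1W(\B)}\le e^{o(L^{d-1})}$ whenever $\B$ has at most $L^{d-1}$ blocks. Outside a negligible event:
\begin{enumerate}
\item there are at most $CL^{d-1}/\log^2L$ heavy blocks, and $W\le CL^{d-1}$;
\item the support of $\theta$ has volume at most $L^{d-1}(\log L)^C$;
\item the cells with more than $\log L$ particles contain $o(L^{d-1})$ particles in all;
\item $|\bar\lambda-1|\le L^{-1/4}$, and $\rho^L$ is within $o(1)$ of $\rho(\chi^L(L\cdot))$.
\end{enumerate}
\end{lem}
\begin{proof}
In a fixed region of volume $v$, sum over the families of animals of diameter at least $k$. Lemma \ref{peierls}, Poisson domination and the Schwarz inequality bound the moment of order $2c_1$ of their weight by $\exp(ve^{-ck})$. Summing over maximal separated families of flagged cells gives the first claim. The same bounds give (1) and (2), since the heavy blocks can be chosen in $e^{o(L^{d-1})}$ ways. Poisson domination gives (3).

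The variable $\Lambda(y)-a^d$ has mean zero given the outside of the cell $y$. The number of plus particles in $y$, minus its mean given the exploration from outside $B_\ell(y)$, has mean zero given the outside of that ball. Split the cells into classes of well separated cells and apply Bernstein's inequality in each class. A deviation $L^{d-1/4}$ of either sum, with bounded coefficients, is negligible. The explored mean is $a^d\rho(\chi^L)+o(1)$, unless a bad cluster of diameter $\ell/10$ meets $B_{2\ell}(y)$. This proves (4).
\end{proof}

\subsection{Births and deaths}
A family of functions $\Phi_y$ is \emph{$v$-sparse} if $\Phi_y$ depends only on $B_{C\ell}(y)$, $|\Phi_y|\lesssim1$, and $\sum_y|\Phi_y|\lesssim v$ outside a negligible event. We use $v=L^{d-1}$ and $v=L^d$. Separated balls are conditionally independent. Chernoff's bound then shows that $\Phi_y$ is sparse if and only if the conditional means of $|\Phi_y|$, given the outside of these balls, are sparse.

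Let $t\in\{\ell,2\ell,4\ell,8\ell\}$. Remove from $B_t(y)$ the rough clusters which touch its complement, and let $O$ be the remaining component which contains $y$. Let $\pi^t_y$ be $\pi$ conditioned on $O$ and on the particles outside $O$. It is a mixture of pure systems.

Let $\TT$ be the event that $O\supset B_{0.9t}(y)$ and that the rough cells of $O$ form a $1$-thin set. When the first condition holds, $\pi^t_y(\TT)\ge1-L^{-50d}$. We put
$$
\Phi^t=1_\TT\,\pi^t_y(\Phi)/\pi^t_y(\TT).
$$

\begin{lem}\label{flow}
Let $|\Phi|\le1$ depend on $B_{C\ell}(y)$, and vanish unless the rough set is $j$-thin in $B_{9\ell}(y)$, where $j\le C(d)$. There is a function $g(x;\omega^+,\omega^-)$ of the same region, supported in $x\in B_t(y)$, with $|g|\lesssim1$ and
\begin{equation}\label{floweq}
E_\pi[(\Phi-\Phi^t)F]=E_\pi\int g(x)\,[F(\omega+x)-F(\omega)]\,dx\qquad\hbox{for all }F=F(\omega).
\end{equation}
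It vanishes unless the rough set is $C(d)j$-thin in $B_{9\ell}(y)$. Conditionally on the outside of $B_{3t/2}(y)$, \eqref{floweq} still holds, and $E_\pi\int|g|\lesssim E_\pi|\Phi|+L^{-50d}$.
\end{lem}

The proof is in the Appendix. To use the lemma we need the Georgii--Nguyen--Zessin identity
\begin{equation}\label{GNZ}
[q]:=E_\pi\int q(x;\omega)f(\omega+x)\,dx=E_\nu\sum_{x\in\omega}\frac{q(x;\omega-x)}{z_x(\omega-x)} .
\end{equation}
If $q$ depends on $\omega^-$, we first average it given $\omega^+$.

Let $\nu'$ be the measure with density $L^{-d}\int f(\omega+x)dx$. By \eqref{GNZ} it is obtained from $\nu$ by removing one particle, and its mass is $E_\nu\bar\lambda\le2$. Let $\bar q$ be the mean of $q$ in $x$, and $\|q\|_{-1}$ the homogeneous $H^{-1}$ norm of $q-\bar q$. Split $\sqrt{f(\omega+x)}$ into its mean in $x$ and a remainder, and expand the square. The Sobolev inequality gives
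\begin{equation}\label{sob}
|[q-\bar q]|\le C\sqrt{D(\nu)}\,\big(E_{\nu'}\|q\|_{-1}^2\big)^{1/2}+CD(\nu)\sup_\omega\|q\|_{d/2}.
\end{equation}
We also have $\|q\|_{-1}\le C\|q\|_{2d/(d+2)}$. So if $|q|\lesssim1$ and $\|q\|_1\lesssim v$, then $|[q]|\lesssim v$, and the last term of \eqref{sob} is $\lesssim vL^{-1-\eta}$.

Let $\gamma_y$ be a smooth probability density on the scale $L^{2/5}$, centred at $y$, and let $\lambda_y=\int\gamma_y\,d\Lambda$. Note that $\gamma_y\le CL^{-6/5}$. Since $\sum_iJ(u-x_i)\Pi^i\le1$, adding a particle changes $\Lambda$ by a measure of bounded mass. So it changes $\lambda_y$ by $O(L^{-6/5})$ and $\mu_0$ by $O(L^{1-d})$.

A \emph{multiplier} is a function $G_y(\omega)$, bounded by $1$, which changes by $O(L^{-6/5})$ when a particle is added. For a $v$-sparse family $\Phi_y$,
\begin{equation}\label{restore}
\Big|\Big[\sum_yG_y\Phi_y\gamma_y\Big]-E_\nu\sum_yG_y\Phi_y\lambda_y\Big|\lesssim vL^{-6/5}.
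\end{equation}
To see this, replace $\omega-x$ by $\omega$ in \eqref{GNZ}. The function $\Phi_y$ changes only if $|x-y|\le C\ell$. These terms are controlled by the bound on $\gamma_y$, the bound $|[q]|\lesssim v$, and Lemma \ref{apriori}(3). The same holds with $L^{-d},\bar\lambda$ in place of $\gamma_y,\lambda_y$.

Let $b_y$ be $\lambda_y-1$ truncated at $1$. It is a multiplier.

\begin{lem}\label{quad}
If $\Phi_y\ge0$ is $v$-sparse, then $Q:=E_\nu\sum_y\Phi_yb_y(\lambda_y-1)\lesssim vL^{-1-\eta}(1+E_\nu|\mu_0|)$.
\end{lem}
\begin{proof}
Take $q=\sum_y\Phi_yb_y\gamma_y$. By H\"older's inequality $\|q\|_{-1}^2\lesssim v^{2/d}\sum_y\Phi_yb_y^2$. We have $b_y^2\le b_y(\lambda_y-1)$, and the last sum changes by $\lesssim1$ when a particle is removed. So \eqref{sob} and \eqref{restore} give
$$
Q\lesssim v^{1/d}\sqrt{D(\nu)(1+Q)}+vL^{-1-\eta}+\sqrt{Q\,v\,E_\nu(\bar\lambda-1)^2}.
$$
Now use $v^{2/d}D(\nu)\le CvL^{-1-2/d}$ and $(\bar\lambda-1)^2\le L^{-5/4}|\mu_0|$.
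\end{proof}

From now on $G$ is either $1$ or $\mu_0$ truncated at $\pm1$. We write $o^*(\cdot)$ for $o(\cdot)(1+E_\nu|\mu_0|)$.

\begin{prop}\label{linear}
Let $\Phi_y$ be $v$-sparse and vanish unless $y$ is tame. Let $t\in\{\ell,4\ell\}$, and let $N_y$ be the number of plus particles in $B_{3t/2}(y)$. Then
\begin{equation}\label{lin}
E_\nu\,G\sum_y\Big\{\Phi_y-\Phi_y^t-\big((\Phi_y-\Phi_y^t)N_y\big)^{2t}(\lambda_y-1)\Big\}=o^*(vL^{-1-\eta/2}).
\end{equation}
If $\Phi_y$ is any $L^{d-1}$-sparse family, then
\begin{equation}\label{DLR}
E_\nu\,G\sum_y\big\{\Phi_y-\pi(\Phi_y\,|\,\omega\hbox{ outside }B_{CR}(y))\big\}=O(L^{d-1-\eta}).
\end{equation}
\end{prop}
\begin{proof}
Let $g_y$ be given by Lemma \ref{flow} and put $\Phi'_y=\int g_y$. The family $\int|g_y|$ is $v$-sparse. Apply \eqref{floweq} to $F=G_yf$, for a multiplier $G_y$. Up to an error $\lesssim vL^{-6/5}$,
$$
E_\nu\sum_yG_y(\Phi_y-\Phi_y^t)=\Big[\sum_yG_yg_y\Big]-E_\nu\sum_yG_y\Phi'_y .
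$$
The function $\sum_yG_y(g_y-\Phi'_y\gamma_y)$ has mean zero and $H^{-1}$ norm $\lesssim L^{2/5}\sqrt v$. By \eqref{sob} and \eqref{restore},
\begin{equation}\label{step}
\Big|E_\nu\sum_yG_y\big\{\Phi_y-\Phi_y^t-\Phi'_y(\lambda_y-1)\big\}\Big|\lesssim vL^{-1-\eta}.
\end{equation}

We use this first with $G_y=G$. Since $|\lambda_y-1-b_y|\le b_y(\lambda_y-1)$, Lemma \ref{quad} allows us to pass from $\lambda_y-1$ to $b_y$ and back. Next we apply \eqref{step} to $\Phi'_y$, with radius $2t$ and multiplier $Gb_y$. This replaces $\Phi'_y$ by $(\Phi'_y)^{2t}$, with an error which is again controlled by Lemma \ref{quad}. Finally, \eqref{floweq} with $F=N_y$ shows that $(\Phi'_y)^{2t}=((\Phi_y-\Phi_y^t)N_y)^{2t}$. This proves \eqref{lin}.

For \eqref{DLR}, remove the plus particles of the ball one by one, and then insert those of an independent conditional sample. The intermediate laws have density at most $e^{CR^d}\lesssim1$. Counting the steps as in the Appendix gives \eqref{floweq}, and hence \eqref{step}, with the conditional mean in place of $\Phi^t$. By Lemma \ref{quad} and the bound $|\mu_0|\le L^{3/4}$, the term with $\lambda_y-1$ is $\lesssim\sqrt{vQ}+Q\lesssim L^{d-9/8}$.
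\end{proof}

\section{Proof of Theorem \ref{GT}}

\subsection{Two replacements}
Apply \eqref{lin} with $t=4\ell$ to the indicator that $y$ is critical. Its conditional means are at most $L^{-40d}$, so the family is $L^{d-1}$-sparse and
\begin{equation}\label{crit}
E_\nu\#\{\hbox{critical cells}\}=o^*(L^{d-2-\eta/2}).
\end{equation}

Change the configuration in a ball of radius $CR$, keeping at most $\log L$ particles in each of its cells. This changes $o(n_L)$ bad cells. If $\theta$ changes near the ball, one of the two configurations has a marked cell within distance $\ell$ and the other has none within distance $9.9\ell$. Then the centre is critical in both, up to probability $L^{-50d}$. The same holds when a single particle is added or removed. So $\theta$ may be treated as a constant under the conditional mean in \eqref{DLR}. The error is controlled by \eqref{crit}, after applying \eqref{DLR} also to the critical cells.

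Let $A$ be a smooth matrix field on $\T$. We apply this to $\int_y\theta(\bT-p\,\Id-\bS):A^L$, set equal to zero if a cell within distance $5k$ has more than $\ell$ particles. By Lemma \ref{apriori}(3) the truncation costs $o(L^{d-1})$. Since $\bT-p\,\Id-\bS$ has conditional mean zero,
\begin{equation}\label{TS}
E_\nu\,G\int\theta(\bT-p\,\Id):A^L=E_\nu\,G\int\theta\,\bS:A^L+o(L^{d-1}).
\end{equation}
By \eqref{Sbound} and Lemma \ref{apriori} the right hand side is at most $C_AL^{d-1}$.

Next we apply \eqref{lin} with $t=\ell$ to the two families
$$
\int_y(\bT-p\,\Id):X^L\otimes\nabla\theta\quad(v=L^{d-1}),\qquad
L\int_y(1-\theta)(\bT-p\,\Id):\nabla X^L\quad(v=L^d),
$$
restricted to tame cells. Suppose that $y$ is tame and not critical. Under $\pi^\ell_y$ and $\pi_y^{2\ell}$, the cell stays tame and $\theta$ does not change on it, except with probability $L^{-40d}$. By Lemma \ref{mixing} and \eqref{response}, the mean of $\bT-p\,\Id$ is then $0$, and its covariance with $N_y$ is $\rho(\chi^L)\,\Id$, up to $O(L^{-30d})$. The critical cells are dealt with by \eqref{crit} and Lemma \ref{quad}.

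To state the result, let $\langle q\rangle=E_\nu\,G\sum_y(\lambda_y-1)\int_yq$ and
$$
q_1=\rho(\chi^L)X^L\cdot\nabla\theta,\qquad q_2=\rho(\chi^L)(1-\theta)\dv X^L .
$$
We have shown that
\begin{equation}\label{pressure}
\begin{split}
E_\nu\,G\int(\bT-p\,\Id):X^L\otimes\nabla\theta&=\langle q_1\rangle+o^*(L^{d-2}),\\
E_\nu\,G\int(1-\theta)(\bT-p\,\Id):\nabla X^L&=\langle q_2\rangle+o^*(L^{d-2}).
\end{split}
\end{equation}

\subsection{The balance of forces}
Let $\Xi$ be $\theta X^L$, smoothed by the mollifier which defines $\bT$, and let $q=\dv_x(z_x\Xi)$. Then $\|q\|_{-1}^2\lesssim L^{d-1}$, so $[q]=o(L^{d-2})$ by \eqref{sob}. By \eqref{GNZ}, $[q]$ is the mean of the left hand side of \eqref{virial}, with $\Xi(x_i)$ evaluated in $\omega-x_i$. This differs from its value in $\omega$ only in critical cells with at most $1+\log L$ particles. The multiplier $G$ can be included, because it changes by $O(L^{1-d})$. Hence
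\begin{equation}\label{balance0}
E_\nu\,G\int(\bT-p\,\Id):\nabla(\theta X^L)=o^*(L^{d-2}).
\end{equation}
With \eqref{TS} and \eqref{pressure} this becomes
\begin{equation}\label{balance}
E_\nu\,G\int\theta\,\bS:(\nabla X)^L=-L\langle q_1\rangle+o^*(L^{d-1}).
\end{equation}

The function $\chi^L$ is locally constant where $\theta<1$. Therefore
\begin{equation}\label{q1}
q_1=q_2-\dv\big(\rho(\chi^L)(1-\theta)X^L\big).
\end{equation}
For $q=q_1,q_2$, replacing $q$ by $\sum_y\gamma_y\int_yq$ increases the $H^{-1}$ norm by at most $C\|q\|_2=o(L^{d/2})$. So \eqref{sob} and \eqref{restore} give
\begin{equation}\label{pair}
\Big|\langle q\rangle-L^{-1}E_\nu\,G\mu_0\!\int q\Big|\le C\sD L^{d/2-2}\big(E_{\nu'}\|q\|_{-1}^2\big)^{1/2}+o(L^{d-2}).
\end{equation}

Choose $X$ with $\int\chi\dv X=1$, and let $G$ be the truncation of $\mu_0$. By Lemma \ref{apriori}(4), $\|\chi^L(L\cdot)-\chi\|_1\le\delta+o(1)$. For small $\delta_1$ this gives $\int q_1\ge\varrho L^{d-1}/2$, while $\|q_1\|_{-1}\le CL^{d/2}$. From \eqref{balance} and \eqref{pair} we get $E_\nu|\mu_0|\le C\sD$. Thus $o^*$ can be replaced by $o$.

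For a smooth field $Y$, apply \eqref{sob} to $q=\dv Y^L$. This gives $|\int\mu^L\dv Y|\le C\sD\|Y\|_2+o(1)$. The compactness of $\mu^L$ and the bound on $\|\mu\|_{H^1}$ follow.

Now let $G=1$. Let $\rho'$ be a smooth function within $\sqrt\delta$ of $\rho(\chi)$ in $L^2$; we may assume $\delta>0$. In $q_2$ and in \eqref{q1}, replace $\rho(\chi^L)(1-\theta)$ by $\rho'(\cdot/L)$. By \eqref{pair}, applied to the differences, the error is at most $C\sD\sqrt\delta L^{d-2}$. The new functions are deterministic and smooth, so we can pass to the limit. Up to $C_X\sD\sqrt\delta$,
\begin{equation}\label{limits}
L^{2-d}\langle q_1\rangle\to\varrho\int\chi\dv(\mu X),\qquad L^{2-d}\langle q_2\rangle\to\int\rho(\chi)\mu\dv X .
\end{equation}
By \eqref{virial}, \eqref{balance0} and \eqref{pressure}, $E_\nu\KK(X)=L^{2-d}(\langle q_2\rangle-\langle q_1\rangle)+o(1)$. This proves \eqref{darcy}. In view of \eqref{balance} and \eqref{limits}, the inequality \eqref{gt} follows from the next proposition.

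\subsection{The entropy bound}
\begin{prop}\label{entropy}
If $a_0$ is small enough and $(\xi,X)$ is admissible, then
$$
E_\nu\Big[\tau\int\chi^L\dv\xi^L-\int\theta\,\bS:(\nabla X)^L\Big]\le\HH(\nu|\pi)+o(L^{d-1}).
$$
\end{prop}
\begin{proof}
\emph{Step 1: localization.} Let $\theta'$ be a cut off with gradient $O(1/\ell)$, equal to $1$ within distance $2\ell$ of the heavy blocks and to $0$ beyond $3\ell$. Since $\theta\theta'=1$ wherever $\chi^L$ jumps, we may replace $\xi^L$ by $\theta\theta'\xi^L$.

We may then replace $\chi^L$ by $\sigma$, with a mean error $o(L^{d-1})$. Indeed, the term with $\dv\xi^L$ is at most $L^{d-2}(\log L)^C$. For the term with $\nabla\theta$ we apply \eqref{lin} and \eqref{crit}, noting that $\sigma\ne\chi^L$ has probability at most $e^{-ck}$ in a pure system. In a block where $\nabla\theta'\ne0$, the isoperimetric inequality shows that $\sigma\ne\chi^L$ on a volume at most $C\log^3L=o(\ell)$.

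\emph{Step 2: covering.} Let $\zeta$ be smooth, with compact support in the unit cube, $0\le\zeta\le1$ and $\int\zeta\ge1-\e$. Tile the torus by a randomly shifted grid of cubes $Q$ of side $R$, and let $\zeta_Q$ be the rescaled copies of $\zeta$. Average over the shift, and freeze the coefficients in each cube. Up to $C\e W$, the integral $\int\sigma\dv(\theta\theta'\xi^L)$ becomes
\begin{equation}\label{flux}
\sum_Q(\theta\theta'\xi^L)(Q)\cdot\int\sigma\nabla\zeta_Q .
\end{equation}
Let $\sw_Q$ be the weight of the big cells which touch $Q$. We have $|\int\sigma\nabla\zeta_Q|\le C_\zeta\min(R^{d-1},R^{-1}\sw_Q^{d/(d-1)})$. For a small $\e_1$, the cubes with $\sw_QR^{1-d}\notin[\e_1,1/\e_1]$ therefore contribute at most $\e W$.

Let $E$ be a set of perimeter at most $C/\e_1$ in the unit cube. By De Giorgi's structure theorem and Vitali's covering theorem, the open cube contains finitely many disjoint closed cylinders with two properties. In each of them $E$ differs from the liquid half by a volume less than $\e^6r^d$. Moreover $|\int_E\nabla\zeta-\sum\zeta(\CC)|\CC|n|<\e\e_1$, where $\zeta(\CC)$ is the value at the centre. These conditions are open in $L^1$. By compactness, a finite list of families serves for all $E$. We apply this to $\{\sigma=1\}$ in each remaining cube on which $\theta\theta'\ne0$. Each cylinder contains at least $c|\CC|$ big cells, so $\sum|\CC|\le CW$.

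Shrink the cylinders about their centres by a factor uniform in $[1-\e,1]$. Those which violated (c), with half its constant, before the shrinking have total area at most $C\e^{1/8}W$. By Markov's inequality, each of the others is clean with probability $1-C\e$. The clean cylinders which violate \eqref{kb} have mean total area $o(L^{d-1})$, by Lemma \ref{KB}, \eqref{DLR} and Lemma \ref{apriori}(2). We keep the clean cylinders which satisfy \eqref{kb}.

Let $W_{\rm out}$ be the weight of the big cells within distance $12\ell$ of a marked cell and farther than $5k$ from the kept cylinders. Averaging the admissibility condition over $\pm n$ shows that $(t\xi,X)$ is admissible for $0\le t\le1$. By \eqref{flux}, \eqref{kb}, (b) and \eqref{Sbound}, the left hand side in the proposition is at most
\begin{equation}\label{last}
E_\nu\Big[\tau\sum|\CC|+Ca_0W_{\rm out}\Big]+C\e^{1/8}L^{d-1}+o(L^{d-1}).
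\end{equation}
The constant in front of $a_0$ depends only on the model. We choose $a_0$ with $Ca_0\le c_1$.

\emph{Step 3: the exponential moment.} Fix the shift and the shrinking factor. Outside a negligible event, the set $\B$ of heavy blocks can be chosen in $e^{o(L^{d-1})}$ ways. Given $\B$, at most $C_\e(L/R)^{d-1}$ cylinders are kept, among $L^{d-1}(\log L)^C$ candidates. This gives again $e^{o(L^{d-1})}$ choices.

For fixed $\B$ and fixed cylinders, we bound $W_{\rm out}$ as follows. We count the cells within distance $20\ell$ of $\B$, or within distance $12\ell$ of a flagged cell farther than $5\ell$ from $\B$. Among them we retain those in rough animals of diameter at least $k$ which stay at distance $2k$ from the cylinders. Their weight is at least $W_{\rm out}$ and at most $W(\B)$. It depends only on the graph at distance more than $k$ from the cylinders. Applying Lemma \ref{cut} to one cylinder after the other, and then Lemma \ref{apriori}, we get
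$$
E_\pi\exp\Big\{(\tau-C\sqrt\e)\sum|\CC|+c_1W_{\rm out}\Big\}\le e^{o(L^{d-1})},
$$
where the exponent is set to zero on the negligible event. We insert the entropy inequality in \eqref{last} and let $\e\to0$.
\end{proof}

\section{Stability of smooth paths}
Let $\Om$ be a smooth path, with $\bar\chi=1_\Om$, and let $(\chi,\mu)$ satisfy \eqref{weak}. After rescaling time and the potentials, we may replace $\tau$ and $\varrho$ by $1$ and $\partial_t\rho$ by $\partial_t\chi$. The conductivities remain $\rho_\pm$.

Let $s$ be the signed distance from $\G=\G_t$, truncated at $\pm1$. For a function $v$ on $\G$, let $\tilde v$ be its extension constant along the normals and $\|v\|_\alpha$ its $C^\alpha$ norm. Let $\phi(s)$ be a smooth even cut off, supported in a tubular neighbourhood, with $\phi(0)=1$ and $0\le\phi\le1-cs^2$. We set
$$
\xi=\phi\nabla s,\quad m=\chi-\bar\chi,\quad w=\mu-\bar\mu,\quad\delta=\|m\|_{L^1},\quad\EE=\FF(\chi,\mu)-\int\chi\dv\xi .
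$$
We also set $b=\sup_{|F|\le1}\int mF^e$, where $F$ runs over smooth functions on $\G$.

\begin{lem}\label{static}
If $\delta$ is small enough, then for every smooth $v$ on $\G$
\begin{equation}\label{lingt}
\Big|\int_\G vw+\int m(\Delta_\G v)^e\Big|\le C\|v\|_{3/2}(\EE+\delta)+C\|v\|_\infty\sqrt\delta\,\|\nabla w\|_{L^2}.
\end{equation}
Moreover $\delta\le C(\EE+b)$, and $\int|ms|\le o(1)(\EE+\delta)$ as $\delta\to0$.
\end{lem}
\begin{proof}
\emph{Step 1: coercivity.} Let $n$ be the outer normal of $\chi$. Since $\FF\ge\Per$,
$$
\int(|n-\xi|^2+s^2)\,d|\nabla\chi|\le C\int(1-\xi\cdot n)\,d|\nabla\chi|\le C\EE .
$$
Testing with $|s|\xi$ gives $\int|s|\,d|\nabla\chi|\le C(\EE+\delta)$. Let $Z$ be a Lipschitz field supported in the tube, with $Z\cdot\nabla s=0$ and $|Z|\le\sqrt{|s|}$. Then
\begin{equation}\label{tang}
\Big|\int m\dv Z\Big|=\Big|\int Z\cdot(n-\xi)\,d|\nabla\chi|\Big|\le C(\EE+\delta).
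\end{equation}
In $\{|s|>\e\}$ the $BV$ norm of $m$ is at most $C_\e(\EE+\delta)$. By the Sobolev inequality $\int|ms|\le\e\delta+C_\e\delta^{1/d}(\EE+\delta)$, which is the last claim.

\emph{Step 2: three forms of the Laplacian.} We claim that
\begin{equation}\label{three}
\int m\dv(\phi^2\nabla\tilde v),\qquad\int m\phi^2\widetilde{\Delta_\G v},\qquad\int m(\Delta_\G v)^e
\end{equation}
differ by $O(\|v\|_{3/2}(\EE+\delta))$. For the first two, apply \eqref{tang} to $\phi^2(\nabla\tilde v-Y)$, where $Y$ has the components of $\nabla_\G v$ in normal coordinates.

For the third, let $v_i$ be the Cartesian components of $\nabla_\G v$ and $Z_i=\phi^2(e_i-\partial_is\nabla s)$. By \eqref{tang} we may replace $\phi^2\nabla\tilde v$ by $\sum_iv_i^eZ_i$. The function $Z_i\cdot\nabla v_i^e-(Z_i\cdot\nabla v_i)^e$ vanishes on $\G$. Its Laplacian is $O(\|v_i\|_{1/2}|s|^{-3/2})$, by interior estimates. The barrier $\sqrt{|s|}$ shows that it is $O(\|v_i\|_{1/2})$. Since $\sum_iZ_i\cdot\nabla v_i=\Delta_\G v$ on $\G$, the claim follows.

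\emph{Step 3: proof of \eqref{lingt}.} Let $X=\tilde v\xi$, let $A$ be the symmetric part of $\nabla X$, and put $\xi_1=2A\xi-(\mathrm{tr}A+\xi\cdot A\xi)\xi$. For every unit vector $n$,
$$
\xi_1\cdot n+A:(\Id-n\otimes n)=(\mathrm{tr}A+\xi\cdot A\xi)(1-\xi\cdot n)-(n-\xi)\cdot A(n-\xi).
$$
Also $|n-\xi|^2\le2(1-\xi\cdot n)$. So $(\xi\pm t\xi_1,\pm tX)$ is admissible for $t=c/\|v\|_1$, and
$$
\Big|\int\chi\dv\xi_1+\int\chi\dv(\mu X)\Big|\le C\|v\|_1\EE .
$$
For $(\bar\chi,\bar\mu)$ the left hand side vanishes. Subtracting, we obtain
$$
\int_\G vw=-\int m\dv\xi_1-\int m\dv(\mu X)+O(\|v\|_1\EE).
$$
The field $\xi_1-\phi^2\nabla\tilde v$ is $\tilde v$ times a smooth field, so Step 2 handles the first term. Since $|X|+|\dv X|\le C\|v\|_\infty$, the second is at most $C\|v\|_\infty(\delta+\sqrt\delta\|\nabla w\|_{L^2}+\delta|\int w|)$. The choice $v=1$ gives $|\int w|\le C(\EE+\delta+\|\nabla w\|_{L^2})$. This proves \eqref{lingt}.

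\emph{Step 4: the bound on $\delta$.} The normal segments on which $\chi$ has an upward jump have measure at most $C\EE$. On each of the others $m$ has one sign. Away from $\G$ we use the Poincar\'e inequality. Hence $\delta\le C\EE+C\sup_{|F|\le1}\int m\phi^2\tilde F$.

Write $F=F_1+\Delta_\G v$ with $F_1=e^{\e\Delta_\G}F$ and $\|v\|_{3/2}\le C\e^{1/4}$. We have $|\phi^2\tilde F_1-F_1^e|\le C_\e|s|$. By Steps 1 and 2,
$$
\int m\phi^2\tilde F\le b+(C\e^{1/4}+C_\e\,o(1))(\EE+\delta).
$$
We choose first $\e$ and then $\delta$ small.
\end{proof}

\begin{prop}\label{stab}
(1) If $U=\bar U$, $\chi_0=\bar\chi_0$ and $e\le\tau\Per(\Om_0)$, then $\chi=\bar\chi$ on $[0,T]$.

(2) Under the smallness condition of Theorem \ref{main}, $\II(\bar\rho)=\tau\Per(\Om_0)+\A(\Om)$.
\end{prop}
\begin{proof}
(1) A weakly continuous path of indicator functions is continuous in $L^1$. So $\delta$ is small for small times. Let
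$$
Y(t)=\mathop{\rm ess\,sup}_{[0,t]}(\EE+\delta)+\int_0^t\|\nabla w\|_{L^2}^2 ,
$$
which is finite.

The smooth path satisfies \eqref{weak} with equality and $e=\Per(\Om_0)$. Subtract this identity from the inequality for $\chi$. The terms linear in $w$ are $\int\bar\rho\nabla w\cdot\nabla(2\bar\mu-\bar U)=\int_\G w\,\NN(2\bar\mu-\bar U)$, to which \eqref{lingt} applies. The terms containing $\rho-\bar\rho$ are $O(\delta+\sqrt\delta\|\nabla w\|_{L^2})$. Since $|\dv\xi-\kappa^e|\le C|s|$, we get
\begin{equation}\label{en}
\EE(t)+c\int_0^t\|\nabla w\|^2_{L^2}\le-\int m_t\dv\xi+C\int_0^t(\EE+\delta)\le Cb(t)+o(1)Y(t)
\end{equation}
as $t\to0$.

To bound $b(t)$, solve $\dot g+\Delta_\G\NN g=0$ backwards from $g(t)=F$. The dot is the derivative along the normal motion. The operator $-\Delta_\G\NN$ is pseudodifferential of order three, with positive principal symbol $(\rho_++\rho_-)|\cdot|^3$, and depends smoothly on time. The propagator of such an equation over a time $h$, multiplied by $h^{\alpha/3}$, is bounded in $OPS^{-\alpha}_{1,0}$ \cite[Ch.~7]{Ku}. For noninteger $\alpha>0$ this class maps $L^\infty$ to $C^\alpha$ \cite[Ch.~13]{Ta}. Hence $\|g(t')\|_\alpha\le C(t-t')^{-\alpha/3}$ for $\alpha=5/4$ and $\alpha=5/2$.

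By the maximum principle, $|\partial_t(g^e)-\dot g^e|\le C\|g\|_{5/4}$. We test the two conservation laws with $g^e$ and use \eqref{lingt} with $v=\NN g$. The leading terms cancel, and
$$
\Big|\frac d{dt'}\int mg^e\Big|\le C\|g\|_{5/2}(\EE+\delta)+C\|g\|_{5/4}\sqrt\delta\,\|\nabla w\|_{L^2}.
$$
Integration gives $b(t)\le Ct^{1/12}Y(t)$. With \eqref{en} and $\delta\le C(\EE+b)$, we find $Y(t)\le o(1)Y(t)$. So $Y$ vanishes for small $t$. Then \eqref{weak} restarts at the end of this interval with the right energy, and the argument continues up to $T$.

(2) Let $\chi=\bar\chi$. The conservation law gives $\nabla U=\nabla\bar U+\nabla w$. Put $e'=e-\Per(\Om_0)$. By \eqref{weak} and \eqref{lingt},
$$
0\le\EE(t)\le e'+\int_0^t\!\!\int_\G Vw\le e'+C\int_0^t\EE .
$$
Thus $\EE\le e'\exp(CT)$. Using \eqref{lingt} again,
$$
\frac14\iint\bar\rho|\nabla U|^2\ge\A(\Om)+\frac12\int_0^T\!\!\int_\G w\,\NN\bar U\ge\A(\Om)-Cc_*\exp(CT)\,e' .
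$$
For small $c_*$ this gives $\II(\bar\rho)\ge\Per(\Om_0)+\A(\Om)$. The choice $\mu=\bar\mu$ gives the opposite inequality.
\end{proof}

\section{Proof of Theorems \ref{upper} and \ref{main}}
Let $\psi$ be smooth in space and constant in time on the intervals $I=[t_1,t_2]$ of a dyadic partition of $[0,T]$. Put
$$
M^\pm(\psi)=\sum_I\Big\{\pm\int\psi_I\,d(\rho^L_{t_2}-\rho^L_{t_1})-\int_I\KK(\nabla\psi_I)\,dt\Big\}.
$$
Under $\bP^L$, $M^+$ is the increment of a martingale. By reversibility, $M^-$ is the increment of a martingale in reversed time. Both have quadratic variation $2L^{1-d}\iint|\nabla\psi|^2d\rho^L\,dt$. The increments of $\rho^L$ are given by $(M^+-M^-)/2$. The laws of $\rho^L$ are therefore exponentially tight in $\XX$ at the speed $L^{d-1}$.

\begin{prop}\label{limit}
Let $Q_L\le e^{KL^{d-1}}\bP^L$ be probabilities supported on shrinking balls around $\rho\in\XX$, with $L^{1-d}\HH(Q_L|\bP^L)\to h$. Then $\rho_t=\rho(\chi_t)$ for all $t$. If $\chi$ is not constant, then $\rho$ is a weak solution with $e+\frac14\iint\rho|\nabla U|^2=h$. Along a subsequence, $E_{Q_L}M^+(\psi)\to\iint\rho\nabla U\cdot\nabla\psi$ for all $\psi$.
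\end{prop}
\begin{proof}
The marginals $\nu_t$ of $Q_L$ have densities at most $e^{KL^{d-1}}$. The perimeter of $\chi^L$ is at most $CW$. So the first claim follows from Lemma \ref{apriori} and compactness in $BV$. The path $\chi$ is then uniformly continuous in $L^1$.

For a dyadic interval $I$, let $\nu_I$ be the average of $\nu_t$ over $I$. The functional $D$ is the Legendre transform of the top of the spectrum of the generator plus a bounded potential. By the Feynman--Kac formula and the entropy inequality, disjoint intervals therefore satisfy
$$
L^3\sum_I|I|\,D(\nu_I)\le\HH(Q_L|\bP^L).
$$
Along a subsequence, every $\nu_I$ thus satisfies \eqref{hyp} with a constant $\sD_I$, and $\sum|I|\sD_I^2\le C$ for disjoint intervals. In particular, for almost every $t$ the $\sD_I$ stay bounded as $I$ shrinks to $t$.

Theorem \ref{GT} applies to all small $I$, with $\delta$ equal to the oscillation of $\chi$ on $I$. The limits $\mu_I$ form a dyadic martingale which is bounded in $L^2_tH^1$. They are the averages of some $\mu\in L^2_tH^1$. Summing \eqref{darcy} over finer and finer partitions we get
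$$
E_{Q_L}\int\KK(\nabla\psi)\,dt\to-\iint\rho\nabla\mu\cdot\nabla\psi .
$$

The variable $\exp\{L^{d-1}(M^+(\psi)-\iint|\nabla\psi|^2d\rho^L)\}$ has $\bP^L$-mean one. By the entropy inequality, $\lim E_{Q_L}M^+(\psi)\le h+\iint\rho|\nabla\psi|^2$. By the Riesz theorem the limit equals $\iint\rho\nabla U\cdot\nabla\psi$ for some $U$. This is the conservation law in \eqref{weak}. It also follows that $E_{Q_L}M^-(\psi)\to\iint\rho\nabla(2\mu-U)\cdot\nabla\psi$.

Let $\psi^-$ be supported before $I$ and $\psi^+$ after $I$. Given the configuration at a time $t\in I$, past and future are independent under $\bP^L$. The chain rule for the entropy gives
$$
\HH(Q_L|\bP^L)\ge\HH(\nu_t|\pi)+L^{d-1}\sum_\pm E_{Q_L}\Big[M^\pm(\psi^\pm)-\iint|\nabla\psi^\pm|^2d\rho^L\Big].
$$
We average over $t\in I$, use the convexity of $\HH$ and apply \eqref{gt}. Then we optimize over $\psi^\pm$, shrink $I$ to a point, and optimize over $(\xi,X)$. For almost every $t$,
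$$
h\ge\FF(\chi_t,\mu_t)+\frac14\int_0^t\!\!\int\rho|\nabla(2\mu-U)|^2+\frac14\int_t^T\!\!\int\rho|\nabla U|^2 .
$$
This is the inequality in \eqref{weak}, with $e=h-\frac14\iint\rho|\nabla U|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $h(\rho)=-\lim_{\delta\to0}\limsup_LL^{1-d}\log\bP^L(\XX_\delta(\rho))$. If it is finite, apply Proposition \ref{limit} to $\bP^L$ conditioned on slowly shrinking balls, along a subsequence. We get $h(\rho)\ge\II(\rho)$; for constant $\chi$ this is trivial, since $\II=0$. Exponential tightness concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $P^L\le\exp\{(\tau\Per(\Om_0)+o(1))L^{d-1}\}\,\bP^L$. So the upper bound in (2) follows from $h\ge\II$ and Proposition \ref{stab}(2).

For (3), let $\rho_0=\bar\rho_0$ and $h(\rho)\le\tau\Per(\Om_0)$. Consider the weak solution given by Proposition \ref{limit}. Letting $t\to0$ in \eqref{weak} gives $e\ge\tau\Per(\Om_0)$. Hence $\nabla U=0$, and $\rho=\bar\rho$ by Proposition \ref{stab}(1). Every other path thus has a neighbourhood of exponentially small $P^L$-probability. By exponential tightness, finitely many neighbourhoods are enough.

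For (1), add the drift $L^{-2}\nabla\bar U(t,x_i/L)$, in microscopic units, to each particle. Call the new law $Q'_L$. By Girsanov's formula
$$
\log\frac{dQ'_L}{dP^L}=Z_L+\frac14L^{d-1}\iint|\nabla\bar U|^2d\rho^L\,dt,
$$
where $Z_L$ has second moment $O(L^{d-1})$ under $Q'_L$. In particular the $Q'_L$ are tight.

Let $\rho$ be in the support of a limit point. Along a subsequence, condition $Q'_L$ on $|Z_L|\le L^{d-3/2}$ and on balls around $\rho$ which shrink so slowly that the event has probability at least $1/\log L$. Proposition \ref{limit} applies to the conditioned laws. Since $\rho$ has a density and $\nabla\bar U$ is piecewise continuous,
$$
h\le\tau\Per(\Om_0)+\frac14\iint\rho|\nabla\bar U|^2 .
$$
Under $Q'_L$, the variable $M^+(\psi)-\iint\nabla\bar U\cdot\nabla\psi\,d\rho^L$ has second moment $O(L^{1-d})$. It follows that $\nabla U=\nabla\bar U$, and then $e\le\tau\Per(\Om_0)$. By Proposition \ref{stab}(1), $\rho=\bar\rho$.

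Hence $Q'_L(\XX_\delta(\bar\rho))\to1$, and $L^{1-d}\log(dQ'_L/dP^L)\to\A(\Om)$ in $Q'_L$-probability. This proves (1).
\end{proof}

We finally check that the theorem is not empty.

\begin{lem}\label{prep}
Let $\Om_0$ be smooth. The $\pi$-probability that $\rho^L$ lies in a given neighbourhood of $\rho(1_{\Om_0})$ is at least $\exp\{-(\tau\Per(\Om_0)+o(1))L^{d-1}\}$. Hence well prepared data exist.
\end{lem}
\begin{proof}
By Lemma \ref{peierls} and symmetry, $\chi^L\equiv0$ with probability tending to $1/2$. On this event the densities of $\omega^+$ and $\omega^-$ are close to $\rho_-$ and $\rho_+$.

Consider the collar of width $2\ell$ around $L\,\partial\Om_0$. Reveal all particles outside it. Reveal also the plus particles joined to its two boundaries by chains with steps at most $3$. With probability at least $1/3$ we are in the situation above and the chains stay within distance $\ell/5$ of the boundaries. Their $3$-neighbourhoods, with those of the boundaries, form two walls $P,M$ which are forbidden to further plus particles.

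Now exchange the signs of all revealed particles on the inner side. This preserves their weight, and multiplies the conditional partition function by $e^{-\sF(P,M)}$. The new configurations have the required profile.

By monotonicity, $\sF(P,M)$ is at most its value for walls at a fixed distance $h$ from $L\,\partial\Om_0$. Cut this thin collar into pieces of a large fixed size. They are almost flat when $L$ is large. By \eqref{lip} and \eqref{tau}, $\sF(P,M)\le(\tau_h\Per(\Om_0)+o(1))L^{d-1}$. We let $h\to\infty$.
\end{proof}

\section{Appendix}
\noindent{\bf Proof of Lemma \ref{flow}.}
Here $C$ depends only on $d$, and $\omega$ denotes the pair $(\omega^+,\omega^-)$. Draw $\omega$ from $\pi$, and draw $\omega'$ independently from $\pi^t_y$. Then
\begin{equation}\label{rep}
E_\pi[(\Phi-\Phi^t)F]=E\Big[\frac{\Phi(\omega)1_\TT(\omega')}{\pi^t_y(\TT)}\big(F(\omega)-F(\omega')\big)\Big].
\end{equation}
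When the integrand is not zero, we join $\omega$ to $\omega'$ by a path of births and deaths and expand the difference along it. Steps which involve minus particles do not change $F$. We let $g(x;\omega)\,\pi(d\omega)dx$ be the signed mean number of steps between $\omega$ and $\omega+x$, weighted as in \eqref{rep}. Then \eqref{floweq} holds. We must find paths whose intermediate laws have density $\lesssim1$ with respect to $\pi$.

\emph{Step 1: exchanging the replicas.} Inside $O$, the union of the two rough sets is $(j+1)$-thin. Its clusters have at most $Cn_L$ cells and avoid the boundary of $O$. We go through the cells of $O$ in a fixed order.

If a cell is quiet in both replicas, we exchange its two contents and give each the sign of its new surroundings. At the first cell of a cluster $Y$ we exchange the two contents of $Y$. We flip the new content of $Y$, if necessary, to match the sign on its outer boundary. We then flip, where necessary, the content of each bounded component of the complement, to match the new sign on its boundary.

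Each of these maps is an involution. It preserves the union of the rough sets and the product measure. So at each stage the law of the first replica is dominated by $\pi$, and at the end the first replica is $\omega'$.

The exchange of a quiet cell is performed by removing the old particles and then inserting the new ones. The intermediate densities are bounded independently of $L$. It remains to perform the exchange of a cluster.

\emph{Step 2: erasing a cluster.} Fix an animal $Y$ with $|Y|\le Cn_L$. Consider the configurations in which the cells adjacent to $Y$ are quiet, with outer sign plus, say. Let $Y'$ be the union of the bounded components of the complement of $Y$ whose boundary is minus. The \emph{erased} configuration is obtained by flipping all signs in $Y'$ and replacing the content of $Y$ by a new Poisson process of plus particles. The configurations before and after an exchange have the same erased configuration. So it is enough to reach the erased one.

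Divide the cells into small cubes of side $b$, and put $\delta'=\delta_0+4b\sqrt d$. Fix the \emph{pattern}, that is, the set $Y'$ and the type (empty, plus or minus) of each small cube of $Y$. There are at most $C_b^{|Y|}$ patterns, with $C_b$ independent of $z$.

Let $\MM$ be the union of $Y'$ and of the minus cubes of $Y$. The unit neighbourhood of $\MM$ lies in $Y\cup Y'$. No small cube of $Y$ within distance $1-\delta'$ of $\MM$ contains a plus particle.

We sweep with the plane $x_1=s$. At stage $s$ the cubes of $Y\cup Y'$ in $\{x_1<s\}$ have been emptied. Those farther than $1$ from $\MM_s=\MM\cap\{x_1\ge s\}$ have been refilled with the content of the erased configuration. To pass from $s$ to $s+b$, we empty the next layer and then refill, one cube and one particle at a time. No new pair of opposite particles within distance $1$ is ever created. The interaction weight is therefore never smaller than that of the original configuration.

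At a given moment, let $B$ be the union of the cubes which have been emptied and not refilled. Let $Y_1$ be the emptied part of $Y$, and $Y_0\subset Y_1$ the union of its originally empty cubes. The original configuration is determined by the present one and by its own content in $(Y_1\setminus Y_0)\cup(B\cap Y')$. Each small cube has a single sign, and $\vol B\le C|Y|$. So integration over this content gives at most $C_b^{|Y|}\exp\{z\vol(Y_1\setminus Y_0)+z\vol(B\cap Y')\}$. The new Poisson particles carry the factor $\exp\{-z\vol(Y_1\setminus B)\}$. The density with respect to $\pi$ is thus at most
\begin{equation}\label{barrier}
C_b^{|Y|}\exp\{z(\vol B-\vol Y_0)\}.
\end{equation}

Let $B'$ be the set of points of $\{x_1<s\}$ within distance $1-\delta'$ of $\MM_s$. The volume of the $r$-neighbourhood of a set, divided by $r^d$, decreases in $r$ \cite{Kn}. Applied to $\MM\cap\{s\le x_1\le s+2\}$, this gives $\vol B\le\vol B'+C\delta'|Y|$.

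We claim that $\vol B'\le\vol Y_0$. A line parallel to the first axis meets $B'$ in a length at most $1-\delta'$. Suppose that the line meets $\MM$ in $\{x_1<s\}$. The segment of length $1-\delta'$ which precedes its first point in $\MM$ lies in $Y$, and its cubes are neither minus nor plus. So it lies in $Y_0$. If the line does not meet $\MM$ in $\{x_1<s\}$, its whole intersection with $B'$ lies in $Y_0$, for the same reason. This proves the claim.

\emph{Step 3: conclusion.} We sum \eqref{barrier} over the animals $Y$ through a given cell and over the patterns. Since $z|Y|\le CK_0\log L$, the result is at most
$$
\exp\{CK_0(\delta'+z^{-1}\log C_b)\log L\}.
$$
This is at most $L^\vartheta$ if we choose first $\delta_0$ and $b$ small and then $z$ large. There are $(\log L)^C$ operations on cubes, and the steps within one cube cost a factor independent of $L$. Hence $|g|\lesssim1$.

Along the path, the rough set is contained in the union of the two original rough sets and of $Cn_L$ further cells. So it is $Cj$-thin, with $C$ independent of $\e_0$. The construction takes place in $B_t(y)$, so it applies conditionally on the outside of $B_{3t/2}(y)$. Finally, by Poisson domination, paths with more than $(\log L)^C$ steps contribute less than $L^{-50d}$ to the mean length. This gives the bound on $E_\pi\int|g|$.
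\qed

\begin{thebibliography}{KORV}
\bibitem[ABC]{ABC} N. Alikakos, P. Bates, X. Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, Arch. Rational Mech. Anal. 128 (1994).
\bibitem[AF]{AF} N. Alikakos, G. Fusco, The spectrum of the Cahn--Hilliard operator for generic interface in higher space dimensions, Indiana Univ. Math. J. 42 (1993).
\bibitem[vdB]{vdB} J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet, Comm. Math. Phys. 152 (1993).
\bibitem[BBP]{BBP} L. Bertini, P. Butt\`a, A. Pisante, On large deviations of interface motions for statistical mechanics models, Ann. Henri Poincar\'e 20 (2019).
\bibitem[Bo]{Bo} T. Bodineau, The Wulff construction in three and more dimensions, Comm. Math. Phys. 207 (1999).
\bibitem[CCO]{CCO} E. Carlen, M. C. Carvalho, E. Orlandi, Approximate solutions of the Cahn--Hilliard equation via corrections to the Mullins--Sekerka motion, Arch. Rational Mech. Anal. 178 (2005).
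\bibitem[CP]{CP} R. Cerf, \'A. Pisztora, On the Wulff crystal in the Ising model, Ann. Probab. 28 (2000).
\bibitem[CCK]{CCK} J. Chayes, L. Chayes, R. Koteck\'y, The analysis of the Widom--Rowlinson model by stochastic geometric methods, Comm. Math. Phys. 172 (1995).
\bibitem[Ch]{Ch} X. Chen, Spectrum for the Allen--Cahn, Cahn--Hilliard, and phase-field equations for generic interfaces, Comm. Partial Differential Equations 19 (1994).
\bibitem[DOPT]{DOPT} A. De Masi, E. Orlandi, E. Presutti, L. Triolo, Glauber evolution with Kac potentials I, Nonlinearity 7 (1994).
\bibitem[Do]{Do} H. Dong, Sharp phase convergence and the initial chemical layer in the Cahn--Hilliard limit, arXiv:2612.27816.
\bibitem[FHLS]{FHLS} J. Fischer, S. Hensel, T. Laux, T. Simon, A weak-strong uniqueness principle for the Mullins--Sekerka equation, arXiv:2404.02682.
\bibitem[FMST]{FMST} T. Funaki, P. van Meurs, S. Sethuraman, K. Tsunoda, Motion by mean curvature from Glauber--Kawasaki dynamics with speed change, arXiv:2202.13286.
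\bibitem[FS]{FS} T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, Comm. Math. Phys. 185 (1997).
\bibitem[GG]{GG} S. Ganguly, R. Gheissari, Polynomial mixing for 2D Ising with plus boundary conditions, arXiv:2611.31180.
\bibitem[GH]{GH} H.-O. Georgii, O. H\"aggstr\"om, Phase transition in continuum Potts models, Comm. Math. Phys. 181 (1996).
\bibitem[GK]{GK} H.-O. Georgii, T. K\"uneth, Stochastic comparison of point random fields, J. Appl. Probab. 34 (1997).
\bibitem[GL1]{GL1} G. Giacomin, J. L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions I, J. Stat. Phys. 87 (1997).
\bibitem[GL2]{GL2} G. Giacomin, J. L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions II, SIAM J. Appl. Math. 58 (1998).
\bibitem[IK]{IK} J. Irving, J. Kirkwood, The statistical mechanical theory of transport processes IV, J. Chem. Phys. 18 (1950).
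\bibitem[JS]{JS} M. Jerrum, A. Sinclair, Approximating the permanent, SIAM J. Comput. 18 (1989).
\bibitem[KO]{KO} K. Kawasaki, T. Ohta, Kinetics of fluctuations for systems undergoing phase transitions: interfacial approach, Physica A 118 (1983).
\bibitem[KOV]{KOV} C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, Comm. Pure Appl. Math. 42 (1989).
\bibitem[KB]{KB} J. Kirkwood, F. Buff, The statistical mechanical theory of surface tension, J. Chem. Phys. 17 (1949).
\bibitem[Kn]{Kn} M. Kneser, \"Uber den Rand von Parallelk\"orpern, Math. Nachr. 5 (1951).
\bibitem[KORV]{KORV} R. Kohn, F. Otto, M. Reznikoff, E. Vanden-Eijnden, Action minimization and sharp-interface limits for the stochastic Allen--Cahn equation, Comm. Pure Appl. Math. 60 (2007).
\bibitem[Ku]{Ku} H. Kumano-go, Pseudo-differential operators, MIT Press, 1981.
\bibitem[LST]{LST} H. Lacoin, F. Simenhaus, F. Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow, J. Eur. Math. Soc. 16 (2014).
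\bibitem[LOP]{LOP} J. L. Lebowitz, E. Orlandi, E. Presutti, A particle model for spinodal decomposition, J. Stat. Phys. 63 (1991).
\bibitem[Or]{Or} E. Orlandi, Spectral properties of integral operators in problems of interface dynamics, arXiv:1411.6896.
\bibitem[Ru]{Ru} D. Ruelle, Existence of a phase transition in a continuous classical system, Phys. Rev. Lett. 27 (1971).
\bibitem[Sp]{Sp} H. Spohn, Interface motion in models with stochastic dynamics, J. Stat. Phys. 71 (1993).
\bibitem[Ta]{Ta} M. Taylor, Partial differential equations III, Springer, 1996.
\bibitem[Ti]{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013).
\bibitem[Va]{Va} S. R. S. Varadhan, Scaling limits for interacting diffusions, Comm. Math. Phys. 135 (1991).
\bibitem[WR]{WR} B. Widom, J. Rowlinson, New model for the study of liquid--vapor phase transitions, J. Chem. Phys. 52 (1970).
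\end{thebibliography}
\end{document}
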